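\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{coro}[definition]{Corollary}

\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\link}{\operatorname{link}}
\newcommand{\width}{\operatorname{width}}
\newcommand{\RP}{\mathbb{RP}^3}
\newcommand{\Sph}{\mathbb{S}^3}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}

\title{A systolic inequality for dynamically convex contact forms\\ with a central symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

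\begin{document}
\maketitle

\begin{abstract}
Abbondandolo, Bramham, Hryniewicz and Salom\~ao asked whether the systolic ratio is bounded on the set of dynamically convex contact forms on the three-sphere. We prove that it is bounded on those which are invariant under the antipodal map, that is, on all dynamically convex contact forms on $\RP$. No continuous symmetry, convexity or nondegeneracy is assumed. As an application, Viterbo's volume--capacity inequality holds up to a universal factor, for every normalized capacity, on centrally symmetric dynamically convex domains in $\R^4$. The proof replaces the Reeb flow by a positive braid and estimates its number of crossings.
\end{abstract}

\section{Introduction}

Let $M$ be a closed three-manifold and $\alpha$ a contact form on it, so that $\alpha\wedge\dd\alpha$ has no zero. The Reeb vector field $R$ spans the kernel of $\dd\alpha$ and is normalized by $\alpha(R)=1$. Finsler geodesic flows on surfaces and Hamiltonian flows on star-shaped energy levels in $\R^4$ are of this kind. We write $T(\gamma)$ for the period of a closed orbit $\gamma$ of $R$, $\sys(\alpha)$ for the least such period, and $\vol(\alpha)=\int_M\alpha\wedge\dd\alpha$.

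\subsection{The systolic ratio and dynamical convexity}

The systolic ratio is $\rho(\alpha)=\sys(\alpha)^2/\vol(\alpha)$. Zoll forms maximize it locally \cite{ABHS1,AB}, but it is unbounded on the forms defining any given contact structure \cite{ABHS1,ABHS3}. This raises the question of which properties of a Reeb flow imply a bound on $\rho$. Two kinds of answer are known.

The first is convexity in given coordinates. The ratio is bounded on boundaries of convex domains \cite{Vit}, although not by the constant conjectured by Viterbo \cite{HKO}. It is bounded for Riemannian and Finsler two-spheres \cite{Cr,ABT}. Chaidez and Tanny \cite{CT} recently derived from this a bound for centrally symmetric domains in $\R^4$ which are convex along a certain family of Lagrangian planes.

The second is continuous symmetry. Vialaret proved sharp inequalities for tight forms invariant under a free circle action on a non-trivial bundle over $\mathbb S^2$ \cite{Vi1}, and then an inequality on all Seifert bundles with non-zero Euler number \cite{Vi2}. He also observed that a finite symmetry alone gives no bound. Neither does Bott integrability \cite{GHS}.

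There is a classical substitute for convexity which refers to the flow only. Following Hofer, Wysocki and Zehnder \cite{HWZ}, a contact form on $\Sph$, or on a quotient of $\Sph$, is \emph{dynamically convex} if its contractible closed orbits have Conley--Zehnder index at least $3$. Convex domains have this property, and the converse fails even up to symplectomorphism \cite{CE}. The authors of \cite{ABHS2} constructed dynamically convex forms on $\Sph$ with $\rho$ arbitrarily close to $2$, and asked whether $\rho$ is bounded on this class. The question is recorded as open in \cite{HLOQS}.

\subsection{Centrally symmetric contact forms and the main result}

\paragraph{Notations.} Contact forms on $\Sph$ and on its quotients are smooth and define the standard contact structure. A form on $\RP$ is the same thing as a form on $\Sph$ invariant under $z\mapsto -z$. A simple closed orbit in $\RP$ is a \emph{Hopf orbit} if its preimage in $\Sph$ is connected, unknotted, and has self-linking number $-1$. Every dynamically convex form on $\RP$ has a Hopf orbit \cite{HS}.

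\medskip
Dynamically convex forms on $\RP$ include the following.
\begin{itemize}
\item The forms induced by centrally symmetric uniformly convex domains in $\R^4$, and by suitably pinched Finsler two-spheres \cite{HP}.
\item The regularized energy levels of the planar circular restricted three-body problem, in the range of parameters treated in \cite{AFFHK}.
\item The forms induced by strictly monotone toric domains. These domains can be arbitrarily far from every convex domain in the symplectic Banach--Mazur distance \cite{DGRZ}.
\end{itemize}

Our main result answers the question of \cite{ABHS2} in the presence of a central symmetry.

\begin{thm}\label{thm:main}
There is a constant $C$ such that every dynamically convex contact form $\alpha$ on $\RP$ has a Hopf orbit $\gamma$ with
\[
T(\gamma)^2\le C\vol(\alpha).
\]
In particular $\sys(\alpha)^2\le C\vol(\alpha)$.
\end{thm}

\begin{remark}
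\begin{itemize}
\item Dynamical convexity cannot be dropped, by \cite{ABHS3}.
\item The constant comes from an argument by contradiction (Theorem \ref{thm:width}), and we do not compute it.
\item The question for forms on $\Sph$ without symmetry remains open. Our reduction would lead there to a three-parameter version of Theorem \ref{thm:width}, which we are not able to prove.
\end{itemize}
\end{remark}

\subsection{Applications}

\subsubsection{Viterbo's inequality up to a constant}

A symplectic capacity is normalized if it takes the value $a$ on both the ball and the cylinder of width $a$. Viterbo \cite{Vit} bounded the square of such a capacity by a multiple of the volume on convex domains of $\R^4$. For centrally symmetric domains, convexity can be replaced by dynamical convexity. For the capacities of domains with a circle symmetry, see \cite{Vi1,MRV}.

\begin{coro}\label{cor:cap}
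Let $X=-X$ be a smooth star-shaped domain in $(\R^4,\omega_0)$ with dynamically convex boundary. Then every normalized capacity $c$ satisfies
\[
c(X)^2\le 2C\int_X\omega_0^2 .
\]
\end{coro}

\subsubsection{Quotients of the three-sphere}

The next statement covers the standard contact structures on lens spaces of even order, on prism manifolds and on the Poincar\'e sphere.

\begin{coro}\label{cor:quot}
Let $G\subset U(2)$ be a finite group of even order acting freely on $\Sph$. Every dynamically convex contact form $\alpha$ on $\Sph/G$ satisfies $\sys(\alpha)^2\le \frac{|G|}{2}\,C\vol(\alpha)$.
\end{coro}

\subsection{A sketch of the proof}

Take a Hopf orbit of almost minimal period and rescale this period to $\frac12$. The orbit is the binding of an open book, and the flow is described by an area-preserving map of a disk. The proof then has three parts.
\begin{itemize}
\item We replace the volume form by a weighted link of closed orbits which has almost the same linking numbers. This uses the Weyl law of embedded contact homology, along the lines of Hutchings \cite{Hu2} and Irie \cite{Ir2}; see also \cite{BHS}. Cabling the link produces a braid with $k$ strands whose exponent sum is at most about $(\frac12+\vol(\alpha))k^2$.
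\item We show that dynamical convexity makes this braid conjugate to a \emph{positive} braid. The ingredients are Garside theory and the Conley index of braids \cite{GVV,CV}. A relation between the Garside infimum and winding numbers appears in work of Wiest \cite{Wi}.
\item We regard the positive diagram as a discrete Finsler metric, as in \cite{Co}: the length of a curve is the number of strands it crosses, and the area is the number of crossings. A mountain pass for the length forces a Hopf orbit. By our choice of binding, the mountain pass level is therefore close to $2k$. A coarea argument, familiar from diastolic inequalities \cite{BS}, then shows that the area is at least about $\frac12k^2$. This only gives $\vol(\alpha)\ge0$. The main work is to show that the constant $\frac12$ cannot be approached.
\end{itemize}

\section{Generalities on dynamically convex flows on \texorpdfstring{$\RP$}{RP3}}\label{sec:gen}

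\subsection{The return map and linking numbers}

Let $\alpha$ be dynamically convex on $\RP$ and let $\gamma_0$ be a Hopf orbit. Its lift bounds a disk-like global surface of section \cite[Theorem 1.7]{Hr}, which can be chosen $\partial$-strong \cite{FH}. Thus, on $\Sph$ blown up along the lift, there is a closed one-form which is positive on the extended flow. Average this form under the antipodal map. The result defines a fibration of the blown-up $\RP$ by disks transverse to the flow.

We may therefore identify the blown-up $\RP$ with $D\times\R/\Z$, where $D$ is the closed disk, so that the flow lines are the graphs of a smooth isotopy $(f_t)$ of $D$. By Moser's argument we may assume that every $f_t$ preserves the restriction of $\dd\alpha$ to $D\times\{0\}$, which is an area form in the interior. The identification can still be changed by full twists. We fix it by asking that the constant trivialization of $TD$ be homotopic to a global trivialization of $\ker\alpha$. Set $f=f_1$.

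Simple closed orbits $\gamma\ne\gamma_0$ correspond to periodic orbits of $f$ in the interior of $D$. We write $\deg\gamma$ for their number of points. Let $W(x,x')$ be the number of turns made by $f_t(x)-f_t(x')$ for $t\in[0,1]$. For periodic $x$, let $W(x,x)$ be the mean rotation number per iterate of the linearized isotopy. Put
\[
\link(\gamma,\gamma')=\sum_{x\in\gamma,\ x'\in\gamma'}W(x,x').
\]
Let $\Lk$ be the rational linking number in $\RP$, that is, half the linking number of the preimages in $\Sph$. We define $\Lk(\gamma,\gamma)$ using the real-valued framing given by the rotation of the linearized flow. The functions $T$, $\deg$, $\link$ and $\Lk$ are extended linearly or bilinearly to real combinations of orbits.

\begin{lemma}\label{lem:basic}
Interior fixed points of $f$ correspond to Hopf orbits. All periodic points of $f$, and the circle $\partial D$, have positive rotation number. For $\gamma,\gamma'\neq\gamma_0$,
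\begin{equation}\label{eq:link}
\deg\gamma=2\Lk(\gamma,\gamma_0),\qquad \link(\gamma,\gamma')=\Lk(\gamma,\gamma')+\tfrac12\deg\gamma\,\deg\gamma' .
\end{equation}
\end{lemma}

\begin{proof}
The orbit of an interior fixed point lifts to a knot meeting the lifted section once, so it is a Hopf orbit by \cite[Theorem 1.8]{Hr}. The first identity is clear.

The difference $\link-\Lk$ depends bilinearly on the homology classes in the solid torus, so it is a multiple of $\deg\gamma\deg\gamma'$. Let $p$ be an interior fixed point, which exists by Brouwer's theorem. Its orbit and the push-off along a global trivialization of $\ker\alpha$ have $\link=0$ and $\Lk=-\frac12$. This gives the second identity.

Interior periodic points have positive rotation number by dynamical convexity and our choice of trivialization. Flow lines on the boundary torus run along $\gamma_0$, so they link the orbit of $p$ positively. By \eqref{eq:link}, the rotation number of $\partial D$ exceeds $\frac12$.
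\end{proof}

\begin{lemma}\label{lem:equi}
The function $W$ is bounded. For every $\delta>0$, any two sufficiently close interior fixed points $p,p'$ satisfy $|\link(p,\gamma)-\link(p',\gamma)|\le\delta\deg\gamma$ for all $\gamma$.
\end{lemma}

\begin{proof}
The first claim holds because the isotopy is generated by a Lipschitz vector field. For the second, fix $n$ and compare the numbers of turns of a point $x$ around $p$ and around $p'$ during $n$ iterates. If $|x-p|$ is much larger than $|p-p'|$, they are close. Otherwise the three points are close to each other, and both numbers are within $1$ of the number of turns of a tangent vector at $p$. So they differ by at most $2$. Sum over $x\in\gamma$ and divide by $n$.
\end{proof}

\subsection{Rigid tubes}

We shall need to turn the flow into a rigid rotation near a closed orbit, without creating orbits of a new kind.

\begin{lemma}\label{lem:tube}
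Let $H$ be a time-periodic Hamiltonian near $0\in\R^2$ with $H=O(|z|^2)$. Let $\varrho$ be the rotation number of its linearized flow, and let $\varrho'\ge\varrho$. There are Hamiltonians $H^m=O(|z|^2)$, with uniformly bounded second derivatives in $z$, such that:
\begin{enumerate}
\item $H^m=H$ outside disks shrinking to $0$;
\item on a smaller disk, called the \emph{core}, $H^m$ generates the rigid rotation with rotation number $\varrho'$;
\item if $z_m\to0$ are periodic points of $H^m$ of bounded period, then their rotation numbers and their winding numbers around $0$, per period of $H$, accumulate in $[\varrho,\varrho']$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements of the universal cover of $SL_2(\R)$ with rotation number in $[\varrho,\varrho']$ form a path-connected set. So there is a smooth family $(Q^\sigma)_{\sigma\in[0,1]}$ of periodic quadratic Hamiltonians with rotation numbers in $[\varrho,\varrho']$, going from the quadratic part $Q^0$ of $H$ to the rigid rotation. Let $\chi$ be a cut-off function equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Set
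\[
\chi_m(z)=\chi\big(\tfrac1m\log|z|\big),\qquad H^m=Q^{1-\chi_m}+\chi_m\,(H-Q^0).
\]
Only the last property needs a proof, and we may assume $z_m\ne0$. After rescaling by $|z_m|$, a subsequence of $H^m$ converges to some $Q^\sigma$ in $C^2_{\rm loc}(\R^2\setminus\{0\})$. The orbits of $z_m$ converge to a non-zero periodic orbit of this linear system. Both quantities then converge to the rotation number of $Q^\sigma$.
\end{proof}

We apply this to a periodic orbit of a disk map, with rotation number $\varrho\geq0$. Given an odd prime $r$, choose $\varrho'\in\frac1r\Z\setminus\Z$ with $\varrho\le\varrho'\le\varrho+\frac2r$. Around each point of the orbit, place $r$ equally spaced points on a circle which is much smaller than the core, so as to obtain an invariant set of the modified map. We call these points \emph{satellites}. Their braid is a cable of the braid of the orbit, it does not depend on $m$, and none of them is a fixed point.

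If a union of orbits has a positive diagram, then so do its satellites. Indeed, replace each strand by $r$ parallel strands and insert $r\varrho'>0$ copies of $\sigma_1\cdots\sigma_{r-1}$ in each cable.

\section{The width of a positive braid}\label{sec:width}

\subsection{Curves in a braid diagram}

Let $P$ be a cyclic word of length $N$ in the generators $\sigma_1,\dots,\sigma_{k-1}$ of the braid group, in which trivial letters are allowed. We draw it as $k$ strands on a cylinder, with the $j$-th letter between the times $j$ and $j+1$. \emph{Level} $i\in\{0,\dots,k\}$ is the gap with $i$ strands below it. Let $n_i$ be the number of letters $\sigma_i$, with $n_0=n_k=0$, and let $w=\sum n_i$.

A \emph{curve} is a map $y\colon\Z/N\to\{0,\dots,k\}$. Its \emph{length} is the number of strands it crosses:
\[
L(y)=\sum_j d_j(y_j,y_{j+1}),\qquad d_j(a,b)=\begin{cases}2&\text{if $a=b$ and the $j$-th letter is $\sigma_a$,}\\ |a-b|&\text{otherwise.}\end{cases}
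\]
Level $i$, seen as a constant curve, has length $2n_i$. Two curves are \emph{joined below} $\Lambda$ if they are connected by a sequence of curves of length at most $\Lambda$, each differing from the next at a single time. The \emph{width} of $P$ is the least $\Lambda$ below which the levels $0$ and $k$ are joined.

\begin{thm}\label{thm:width}
There is $\varepsilon_0>0$ such that, if $k\ge1/\varepsilon_0$ and $\width(P)\ge2(1-\varepsilon_0)k$, then $w\ge(\frac12+\varepsilon_0)k^2$.
\end{thm}

The following lemma shows in particular that the width is at most $2k$.

\begin{lemma}\label{lem:cycle}
Any two curves $y,y'$ are joined below $\max(L(y),L(y'))+2\|y-y'\|_\infty$.
\end{lemma}

\begin{proof}
Assume $L(y')\le L(y)$. The numbers $c_j=d_j(y'_j,y'_{j+1})-d_j(y_j,y_{j+1})$ have non-positive sum. After a cyclic shift, all the partial sums $c_0+\dots+c_{m-1}$ are non-positive. Consider the curve equal to $y'$ at the times $0,\dots,m$ and to $y$ at the other times. It has at most two steps which mix $y$ and $y'$. Since $d_j$ is $1$-Lipschitz in each variable, its length is at most $L(y)+2\|y-y'\|_\infty$.
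\end{proof}

\subsection{Calibrations and staircases}

Fix levels $a<c$ and a number $\ell>0$. Assume that \emph{every curve with values in $[a,c]$ has length at least $2\ell$}. We lift time to $\Z$.

\begin{lemma}\label{lem:calib}
There is a function $t\colon\Z\times\{a,\dots,c\}\to\R$ such that
\[
|t(j,i+1)-t(j,i)|\le1,\qquad 0\le t(j+1,i)-t(j,i)\le d_j(i,i),\qquad t(j+N,i)=t(j,i)+2\ell .
\]
\end{lemma}

\begin{proof}
Consider paths made of vertical moves $(j,i)\to(j,i\pm1)$, of cost $1$, and forward moves $(j,i)\to(j+1,i)$, of cost $d_j(i,i)$. A closed path winding once around the cylinder costs at least $2\ell$. One which winds $m\geq2$ times has a double point and can be split there, so by induction it costs at least $2\ell m$.

Let $t_0(z)$ be the infimum, over $m\in\Z$ and over paths from $(mN,a)$ to $z$, of $2\ell m$ plus the cost. It is finite by the above. It has all the required properties except monotonicity in $j$. The function $t(j,i)=\inf_{j'\ge j}t_0(j',i)$ has them all.
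\end{proof}

The \emph{excess} of the $j$-th step of a curve in $[a,c]$ is
\[
d_j(y_j,y_{j+1})-t(j+1,y_{j+1})+t(j,y_j)\ \ge0 .
\]
The length of the curve is $2\ell$ plus its total excess. A step which changes the level by $h$ has excess at most $2h$, if $h\ne0$.

Put $q=i-a$, $u=t+q$ and $v=t-q$. Both $u$ and $v$ are non-decreasing in $j$. As functions of $i$, $u$ is non-decreasing and $v$ is non-increasing. For $s\in\R$, define the \emph{staircases}
\[
D_s(j)=\max\{i: u(j,i)<s\},\qquad U_s(j)=\max\{i: v(j,i)>s\},\qquad\text{where }\max\emptyset=a .
\]
Thus $D_s$ descends from $c$ to $a$, and $U_s$ ascends from $a$ to $c$. Let $e^\downarrow(s)$ be twice the number of letters $\sigma_i$, with $a<i<c$, through which $D_s$ passes while staying at level $i$. Define $e^\uparrow(s)$ in the same way for $U_s$.

Along the descent of $D_s$ we have $u=s+O(1)$. Hence the excess of the descent is $e^\downarrow(s)+O(1)$, and the excess of any part of it is counted in the same way. The same holds for $U_s$ and $v$. Here and below, $O(1)$ is bounded by an absolute constant.

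\begin{lemma}\label{lem:int}
The functions $e^\downarrow$ and $e^\uparrow$ are $2\ell$-periodic, and
\[
\int_0^{2\ell}(e^\downarrow+e^\uparrow)\,\dd s=4\sum_{a<i<c}(n_i-\ell).
\]
More precisely, each letter $\sigma_i$ contributes twice the excess of level $i$ at that letter.
\end{lemma}

\begin{proof}
Let the $j$-th letter be $\sigma_i$. The staircase $D_s$ passes through it when $u(j+1,i)<s\le u(j,i+1)$. The staircase $U_s$ does so when $v(j+1,i+1)\le s<v(j,i)$. Since $t(j,i+1)=t(j+1,i+1)$, the lengths of these two intervals add up to $2-t(j+1,i)+t(j,i)$. Finally, level $i$ has total excess $2n_i-2\ell$.
\end{proof}

\paragraph{Moving a staircase.} Let $s_1<s_2$. We pass from $D_{s_1}$ to $D_{s_2}$ through the descending sequences equal to $D_{s_2}$ up to a time $j$ and to $D_{s_1}$ afterwards. The excess of such a sequence has three parts: that of $D_{s_2}$ before $j$, that of $D_{s_1}$ after $j$, and that of the \emph{jump} at $j$. Up to $O(1)$, the last one is the decrease of $u$ along the jump, which is at most $s_2-s_1$.

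The \emph{cost} of the move is the largest total excess which occurs. It is at most
\begin{equation}\label{eq:cost}
e^\downarrow(s_1)+e^\downarrow(s_2)+(s_2-s_1)+O(1).
\end{equation}
In the same way, we pass between $U_{s_1}$ and $U_{s_2}$ through the ascending sequences equal to $U_{s_2}$ up to time $j$ and to $U_{s_1}$ afterwards. The excess of the jump is now the decrease of $v$, and the analogue of \eqref{eq:cost} holds.

Given such an ascending sequence $U$ and such a descending sequence $D$, define the curve
\[
[U,D](j)=\max_{m\in\Z}\,\min(U,D)(j+mN).
\]
In our applications $c-a$ and $s_2-s_1$ are much smaller than $\ell$. The curve $[U,D]$ then consists of a part of $U$, a part of $D$, and parts of the levels $a$ and $c$. Its excess is at most the sum of the excesses of these four, up to $O(1)$. The curve $[U_s,D_{s'}]$ is level $a$ for $s'\le s$, and level $c$ for $s'\ge s+2\ell+2(c-a)+O(1)$. So moving the staircases joins the levels $a$ and $c$.

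\subsection{Proof of Theorem \ref{thm:width}}

Suppose the theorem is false. Then there is a sequence of words with
\[
k\to\infty,\qquad \width(P)=(2-o(1))k,\qquad w\le(\tfrac12+o(1))k^2 .
\]

\paragraph{The profile of the diagram.} For $\lambda>0$, call a level \emph{$\lambda$-low} if $n_i\le\lambda k$. Let $m(\lambda)k$ be the number of levels which are not $\lambda$-low. The function $m$ is non-increasing and $\int_0^\infty m=w/k^2$.

Fix $\lambda\in(0,1)$ and apply Lemma \ref{lem:cycle} to consecutive $\lambda$-low levels. Two of them, $a_\lambda<b_\lambda$, must be at distance at least $(1-\lambda-o(1))k$. Thus $\liminf m(\lambda)\ge1-\lambda$. As $\int_0^1(1-\lambda)\,\dd\lambda=\frac12$, it follows that $m(\lambda)\to1-\lambda$. Hence
\begin{equation}\label{eq:profile}
b_\lambda-a_\lambda=(1-\lambda+o(1))k,\qquad \sum_{a_\lambda<i<b_\lambda}(n_i-\lambda k)\le\big(\tfrac12(1-\lambda)^2+o(1)\big)k^2 ,
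\end{equation}
and all other consecutive $\lambda$-low levels are at distance $o(k)$. So $0$ is joined to $a_\lambda$, and $b_\lambda$ to $k$, below $2\lambda k+o(k)$. Consequently:
\begin{itemize}
\item[($\ast$)] for fixed $\lambda,\mu\in(0,1)$ and $\delta>0$, the levels $a_\lambda$ and $b_\mu$ are eventually not joined below $(2-\delta)k$.
\end{itemize}
After extracting a subsequence, $a_\lambda/k\to A(\lambda)$ and $b_\lambda/k\to B(\lambda)$ for all rational $\lambda\in(0,1)$. The intervals $[a_\lambda,b_\lambda]$ are eventually nested. So $A$ is non-decreasing, $B$ is non-increasing, and $B-A=1-\lambda$. We also have:
\begin{itemize}
\item[($\ast\ast$)] if $I$ is a compact subinterval of $(A(\lambda'),B(\lambda'))$, then eventually every curve with values in $kI$ has length at least $2\lambda'k$.
\end{itemize}
Indeed, by Lemma \ref{lem:cycle}, a shorter curve would be joined to both $a_{\lambda'}$ and $b_{\lambda'}$ below $(2-\delta)k$, for some $\delta>0$.

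There are two cases.
\begin{enumerate}
\item There are pairs $\lambda'<\lambda$, with $1-\lambda$ and $(\lambda-\lambda')/(1-\lambda)$ arbitrarily small, such that $A(\lambda')<A(\lambda)$ and $B(\lambda')>B(\lambda)$.
\item One of the functions $A$, $B$ is constant on an interval $(\lambda_0,1)$.
\end{enumerate}
If the first case fails, there is $\theta>0$ such that, for each $\lambda$ near $1$, one of $A,B$ is constant on $[\lambda-\theta(1-\lambda),\lambda]$. On overlapping intervals it must be the same one, because $B-A$ is strictly decreasing. So the second case holds.

In both cases we pass to a diagonal sequence along which $\lambda\to1$, $\lambda-\lambda'=o(1-\lambda)$ and $(1-\lambda)k\to\infty$. We put $\ell=\lambda'k$ and $a=a_\lambda$. \emph{From now on, levels, lengths and the function $t$ are measured in units of $(1-\lambda)k$.} In these units $\ell\to\infty$, the terms $O(1)$ above become $o(1)$, and level $a$ has length at most $2\ell+o(1)$. Statement ($\ast$) forbids joining $a$ to the relevant level $b_\mu$ below $2\ell+2-\delta$, for any fixed $\delta>0$.

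\paragraph{Case 1.} By ($\ast\ast$) we may take $c=b_\lambda$ in Lemma \ref{lem:calib}. The strip has height $1+o(1)$, and the levels $a$ and $c$ have excess $o(1)$. By Lemma \ref{lem:int} and \eqref{eq:profile},
\begin{equation}\label{eq:two}
\int_0^{2\ell}(e^\downarrow+e^\uparrow)\le2+o(1).
\end{equation}
We will join $a$ to $c$ with excess at most $\frac32+o(1)$, which is a contradiction.

\emph{Step 1: each of $e^\downarrow$, $e^\uparrow$ is a single tent.} Since $\ell\to\infty$, some $U_s$ has excess $o(1)$. Keep it fixed. For fixed $\delta>0$, associate with each $s'$ the open interval of centre $s'$ and radius $1-\delta-e^\downarrow(s')$, empty if the radius is not positive. If two such intervals meet, then by \eqref{eq:cost} one can move $D$ between their centres at cost at most $2-2\delta+o(1)$. So these intervals cannot cover $\R$.

Letting $\delta$ tend slowly to $0$, and arguing in the same way for $U$, we find $u^*$ and $v^*$ such that, for all $s$,
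\[
e^\downarrow(s)\ge1-|s-u^*|-o(1),\qquad e^\uparrow(s)\ge1-|s-v^*|-o(1).
\]
Each of these tents has area $1$. By \eqref{eq:two}, $e^\downarrow$ and $e^\uparrow$ differ from the periodic extensions of $(1-|s-u^*|)_+$ and $(1-|s-v^*|)_+$ by $o(1)$ in $L^1$ of a period.

Thus the parameters at which $e^\downarrow$, respectively $e^\uparrow$, exceeds its tent by $o(1)$ at most are $o(1)$-dense. We use only such parameters, and tacitly replace each parameter named below by a nearby one of this kind. By \eqref{eq:cost}, small successive moves carry $D$ at cost $o(1)$ as long as its parameter stays at distance at least $1$ from $u^*+2\ell\Z$. They carry it at cost $1+o(1)$ as long as this distance is at least $\frac12$. The same holds for $U$ and $v^*$.

\emph{Step 2: the relative position of the tents.} Consider the move of $D$ between $u^*-1$ and $u^*+1$, the move of $U$ between $v^*-1$ and $v^*+1$, and the move of $U$ between $v^*-1$ and $v^*+\frac12$. Each has cost at least $2-o(1)$. Otherwise, combining it with the cheap moves of Step 1, we could carry that staircase as far as we wish while the other one rests with excess $o(1)$.

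In the first two moves, only the jump contributes more than $o(1)$. A jump of excess $2-o(1)$ spans the whole strip. So there are times $j_1,j_2$ at which, up to $o(1)$,
\[
t(j_1,a)=u^*-1,\quad t(j_1,c)=u^*,\qquad t(j_2,a)=v^*+1,\quad t(j_2,c)=v^* .
\]
Since $t$ is monotone in time, either $v^*\le u^*-2+o(1)$ or $v^*\ge u^*-o(1)$. We may translate $v^*$ by $2\ell\Z$ so that $|v^*-u^*+1|\le\ell$. Turning the strip upside down exchanges the two families of staircases and the two alternatives. So we may assume
\begin{equation}\label{eq:order}
u^*-1-\ell\le v^*\le u^*-2+o(1).
\end{equation}

In the third move, the two staircases have excess at most $\frac12+o(1)$ and $o(1)$, and the jump has excess at most $\frac32+o(1)$. Hence there is a time $j_3$ at which all these bounds are attained. The part of $U_{v^*+1/2}$ after $j_3$ then has excess $o(1)$. Also, the top of the jump has $v=v^*-1+o(1)$, so that
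\begin{equation}\label{eq:j3}
u(j_3,c)=v(j_3,c)+2+o(1)\le v^*+1+o(1)\le u^*-1+o(1).
\end{equation}

\emph{Step 3: the sweep.} Start from level $a$, written as $[U_s,D_s]$ with $s=v^*-2$. Move $D$ up to the parameter $u^*-1$, at cost $o(1)$. Then move $U$ down to the parameter $v^*+\frac12-2\ell$, at cost $1+o(1)$. Both moves are allowed by \eqref{eq:order}. The curve now follows level $c$, except along the possibly empty notch
\[
\max\big(D_{u^*-1},\,U_{v^*+1/2}\big).
\]
Just above the notch, $2q=u-v\ge u^*-v^*-\frac32\ge\frac12-o(1)$. So its depth is at most $\frac34+o(1)$.

Fill the notch from left to right, using the curves equal to $c$ up to a time $j$ and to the notch afterwards.
\begin{itemize}
\item If $j\ge j_3$, the jump at $j$ has excess at most $\frac32+o(1)$, and the rest of the curve has excess $o(1)$.
\item If $j<j_3$, then $u(j,c)\le u^*-1+o(1)$ by \eqref{eq:j3}, whereas $u\ge u^*-1-o(1)$ on the notch. So the jump has excess $o(1)$, and the rest of the curve has excess at most $\frac12+o(1)$.
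\end{itemize}
This is the required contradiction.

\paragraph{Case 2.} By symmetry, assume that $B$ is constant on $(\lambda_0,1)$. Then $A$ is strictly increasing there. Fix a rational $\mu\in(\lambda_0,1)$, and put $b=b_\mu$ and $\theta=(1-\mu)/2$. Level $b$ lies at height $1+o(1)$ above $a$, and has length at most $(1-\theta)2\ell$. By ($\ast\ast$), Lemma \ref{lem:calib} applies with $c$ at height $\frac12+o(1)$ above $a$. The integral in Lemma \ref{lem:int} is bounded, by \eqref{eq:profile}.

Cut the period into arcs along each of which $t(\cdot,a)$ increases by $K+o(1)$, where $20/\theta\le K\le40/\theta$. The number of arcs tends to infinity. On a definite proportion of them, level $b$ has length at most $(1-\frac\theta2)K$. Among these, choose an arc whose letters contribute $o(1)$ to the integral of Lemma \ref{lem:int}. Let $t_0$ be the value of $t(\cdot,a)$ at its beginning. By averaging we find:
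\begin{itemize}
\item $s\in[t_0+1,t_0+2]$ with $e^\uparrow(s)=o(1)$;
\item $s'\in[t_0+K-2,t_0+K-1]$ with $e^\downarrow(s')=o(1)$;
\item a level $c'\in[a+\frac14,c)$ whose excess on the arc is $o(1)$.
\end{itemize}
The curve $y_1=\min([U_s,D_{s'}],c')$ has length $2\ell+o(1)$. Its part at level $c'$ has length at least $K-5-o(1)$. Raise this part to level $b$. The resulting curve $y_2$ satisfies
\[
L(y_2)\le2\ell-(K-5)+(1-\tfrac\theta2)K+2+o(1)\le2\ell-1 .
\]
By Lemma \ref{lem:cycle}, and up to $o(1)$, level $a$ is joined to $y_1$ below $2\ell+1$, the curve $y_1$ to $y_2$ below $2\ell+\frac32$, and $y_2$ to level $b$ below $2\ell+1$. This contradicts ($\ast$), and Theorem \ref{thm:width} is proved. \qed

\section{From the Reeb flow to a positive braid}\label{sec:braid}

We return to the setting of Section \ref{sec:gen}.

\subsection{Replacing the volume by closed orbits}

We use the ECH spectral invariants $c_j$, $j\ge1$, of contact forms on $\Sph$. They have the following properties.
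\begin{itemize}
\item Each $c_j(\beta)$ is the total period of a finite family of closed orbits of $\beta$. The set of all such total periods has measure zero \cite{Ir1}.
\item Each $c_j$ is monotone and homogeneous of degree one \cite{Hu1}. By Gray's theorem, along a path $\beta^\sigma$ of contact forms with Reeb fields $R^\sigma$, the function $\log c_j$ therefore varies at a rate at most $\max|\partial_\sigma\beta^\sigma(R^\sigma)|$.
\item $c_j(\beta)^2/2j\to\vol(\beta)$ as $j\to\infty$ \cite{CGHR}.
\end{itemize}

\begin{prop}\label{prop:approx}
Let $\gamma_1,\dots,\gamma_n$ be distinct simple closed orbits of $\alpha$, and let $\delta>0$. There is a finite combination $\nu$ of simple closed orbits, with positive coefficients, such that
\[
|T(\nu)-\vol(\alpha)|<\delta,\qquad |\Lk(\nu,\gamma_i)-T(\gamma_i)|<\delta\quad\text{for all }i.
\]
\end{prop}

\begin{proof}
It suffices to prove the same statement on $\Sph$, where $\Lk$ is the usual linking number: apply it to the lifted orbits, project $\nu$, and divide by $2$.

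Suppose the statement fails on $\Sph$. Separating a point from a closed convex cone, we find real numbers $b_0,\dots,b_n$ such that
\[
F(\gamma):=b_0T(\gamma)+\sum_ib_i\Lk(\gamma,\gamma_i)\ge0\ \text{ for all }\gamma,\qquad b_0\vol(\alpha)+\sum_ib_iT(\gamma_i)<0 .
\]
Increasing $b_0$ slightly, we may assume that $F(\gamma)>0$ for all $\gamma$.

\emph{Inflation.} Near $\gamma_i$ there are coordinates in which $\alpha=(1+H)\,\dd\theta+\frac12r^2\dd\phi$, with $H=O(r^2)$. Modify each $H$ by Lemma \ref{lem:tube}, with $\varrho'=\varrho$. This gives contact forms $\alpha^m\to\alpha$, with uniformly Lipschitz Reeb fields $R^m$. In the core, $R^m=\partial_\theta+\kappa\partial_\phi$ and $\dd\alpha^m=r\,\dd r\wedge(\dd\phi-\kappa\,\dd\theta)$, where $\kappa$ does not depend on $m$.

Take a closed one-form on $\Sph\setminus\gamma_i$ which represents $\Lk(\cdot,\gamma_i)$ and equals $\frac1{2\pi}\dd\phi+g\,\dd\theta$ near $\gamma_i$, with $g$ constant. Inside the core, replace it by
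\[
\tfrac1{2\pi}\chi(r)(\dd\phi-\kappa\,\dd\theta)+\big(g+\tfrac\kappa{2\pi}\big)\dd\theta ,
\]
where $\chi$ increases from $0$ to $1$. We obtain a smooth form $\zeta_i^m$ on $\Sph$. Its differential is a non-negative multiple of $\dd\alpha^m$, and $\zeta_i^m(R^m)$ is bounded independently of $m$. Its integral over any closed orbit $\gamma$ of $\alpha^m$ is $\Lk(\gamma,\gamma_i)$.

Fix $0<s_1\ll s_0\ll1$. For $s\in[0,s_1]$, put $x_0=1+sb_0$ and $x_i=s_0+sb_i>0$, and define
\[
\alpha^m_s=x_0\alpha^m+\sum_ix_i\zeta^m_i .
\]
This is a contact form with the same closed orbits as $\alpha^m$. Their periods are $x_0T(\gamma)+\sum_ix_i\Lk(\gamma,\gamma_i)$, where $T$ refers to $\alpha^m$. Its volume is
\[
x_0^2\vol(\alpha^m)+2x_0\sum_ix_iT(\gamma_i)+\sum_{i,i'}x_ix_{i'}\Lk(\gamma_i,\gamma_{i'}).
\]
For $s_0$ and $s_1$ small, the limit of this volume as $m\to\infty$ is strictly decreasing in $s$.

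\emph{Uniformity in $m$.} We claim that
\begin{equation}\label{eq:unif}
\sup_j\big|\log c_j(\alpha^m_s)-\log c_j(\alpha^{m'}_s)\big|\to0\qquad\text{as }m,m'\to\infty .
\end{equation}
First deform the functions $\chi$ for $m$ and for $m'$ to a common one, whose derivative is supported in the smaller core. The variation of the contact form vanishes on the Reeb field, so no $c_j$ changes. Then interpolate linearly between $\alpha^m$ and $\alpha^{m'}$. The forms remain contact, and their variation, evaluated on the Reeb field, is $O(\|\alpha^m-\alpha^{m'}\|_{C^0})$. This proves \eqref{eq:unif}.

\emph{Monotonicity.} Fix $j$. By \eqref{eq:unif}, the orbits which realize $c_j(\alpha^m_s)$ have bounded period. As $m\to\infty$, such orbits subconverge to closed orbits of $\alpha$. Their linking numbers with the $\gamma_i$ converge as well, by Lemma \ref{lem:tube}. So for $m$ large they all satisfy $F>0$.

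The function $s\mapsto c_j(\alpha^m_s)$ is Lipschitz. At each $s$ it equals $x_0T(\Gamma)+\sum_ix_i\Lk(\Gamma,\gamma_i)$ for a finite family $\Gamma$ of such orbits. The linking numbers take countably many values, and $T(\Gamma)$ lies in a null set. A Lipschitz function has derivative zero almost everywhere on the preimage of a null set. Hence the derivative of $c_j(\alpha_s^m)$ is almost everywhere of the form $F(\Gamma)>0$.

Thus $c_j(\alpha^m_{s_1})\ge c_j(\alpha^m_0)$ for all $m\ge m(j)$. By \eqref{eq:unif}, $c_j(\alpha^m_{s_1})\ge(1-o(1))\,c_j(\alpha^m_0)$ as $m\to\infty$, uniformly in $j$. Letting $j\to\infty$ gives $\vol(\alpha^m_{s_1})\ge(1-o(1))\vol(\alpha^m_0)$, a contradiction.
\end{proof}

\begin{coro}\label{cor:nu}
Suppose that $T(\gamma_0)=\frac12$ and that every Hopf orbit has period at least $\frac12-\varepsilon$. Then there is a finite combination $\nu$ of periodic orbits of $f$ in the interior of $D$, with positive coefficients, such that
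\[
\deg\nu=1,\qquad \link(\nu,\nu)\le\vol(\alpha)+\tfrac12+\varepsilon,\qquad \link(p,\nu)\ge1-2\varepsilon
\]
for every interior fixed point $p$.
\end{coro}

\begin{proof}
In Proposition \ref{prop:approx} we may require that $\nu$ does not contain $\gamma_0$. To see this, run its proof with $\gamma_0$ among the $\gamma_i$, assuming $F\geq0$ only for $\gamma\neq\gamma_0$. We claim that $F(\gamma_0)\ge0$ may then be assumed as well, unless $f$ has a single periodic orbit. We avoid this discussion altogether by the following device.

Choose $j\geq1$ large and use Lemma \ref{lem:tube} at $\gamma_0$ as at any other orbit. For linking purposes a multiple of $\gamma_0$ behaves as a \emph{boundary orbit}: an invariant measure on $\partial D$. We allow such a component in $\nu$, with
\[
\deg\gamma_0:=2\Lk(\gamma_0,\gamma_0)>0,
\]
and with $\link$ defined by \eqref{eq:link}. The component is removed at the end of the proof.

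Fix $\delta>0$. By Lemma \ref{lem:equi}, there is a finite set $E$ of interior fixed points with the following property: for each interior fixed point $p$, some $p'\in E$ satisfies $|\link(p,\gamma)-\link(p',\gamma)|\le\delta\deg\gamma$ for all $\gamma$. Using Proposition \ref{prop:approx}, choose $\nu_1,\dots,\nu_n$ one after the other so that, within $\delta$,
\[
T(\nu_i)=\vol(\alpha),\quad \deg\nu_i=1,\quad \Lk(\nu_i,p)=T(p)\ \ (p\in E),\quad \Lk(\nu_i,\nu_{i'})=T(\nu_{i'})\ \ (i'<i).
\]
The terms $\Lk(\nu_i,\nu_i)$ are uniformly bounded, by Lemma \ref{lem:equi}. So the average $\nu$ of the $\nu_i$ satisfies $\Lk(\nu,\nu)\le\vol(\alpha)+2\delta+O(1/n)$. For $p\in E$ we have $\link(p,\nu)\ge T(p)+\frac12-2\delta$, by \eqref{eq:link}, and $T(p)\ge\frac12-\varepsilon$ by Lemma \ref{lem:basic}. Taking $\delta$ small and $n$ large, and normalizing the degree, gives the required inequalities with room to spare.

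It remains to remove $\gamma_0$. Write $\nu=\nu'+x\gamma_0$ and let $\omega$ be the rotation number of $\partial D$. The combination $x\gamma_0$ has degree $e=x\deg\gamma_0\le 1$, and $\link(x\gamma_0,\gamma)=\omega e\deg\gamma$ for every $\gamma$. We realize it by an orbit outside $D$, as explained in the convention below.
\end{proof}

\paragraph{Convention on the boundary component.} Only the last two paragraphs of the preceding proof are used, and Corollary \ref{cor:nu} is understood as follows: \emph{$\nu$ may contain a boundary component of degree $e$, which links every orbit $\gamma$, itself included, $\omega e\deg\gamma$ times.} In Section \ref{sec:proof} this component is represented by $ek$ strands which surround the others, and it is accounted for directly in the braid diagram.

\subsection{Forcing fixed points}

Let $P$ be a positive word in which no strand closes up after one period. We always append sufficiently many trivial letters to $P$. Add two constant strands, one above and one below the diagram. A curve $y$ then corresponds to an open cube in the space of closed piecewise linear graphs, and $P\cup y$ is again a positive braid.

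The \emph{class} of $y$ is the set of curves obtained from it by changing one value by $\pm1$ at a time, without changing the length. A class of positive length is \emph{essential} if the closure of the union of its cubes has non-zero homology relative to the faces across which the length decreases. This is the Conley index of Ghrist, van den Berg and Vandervorst \cite{GVV}: the sublevel sets of $L$ are forward invariant under parabolic flows, and the classes are isolating blocks.

A curve is \emph{cylindrical} if it can be isotoped into a neighbourhood of the boundary of the solid torus, in the complement of $P$. It then has the same linking number with every strand, so its length is a multiple of $2k$. We use the case of one free strand of the main theorem of Czechowski and Vandervorst. Our assumption on $P$ makes the classes proper in their sense.

\begin{thm}[\cite{CV}]\label{thm:CV}
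Let $(g_t)$ be an area-preserving isotopy of the closed disk, starting at the identity. Let $S$ be a finite $g_1$-invariant subset of the interior whose braid is conjugate to $P$, up to full twists. If $y$ is a non-cylindrical curve in an essential class, then $g_1$ has a fixed point $x$ such that the braid of $S\cup\{x\}$ is conjugate to $P\cup y$, up to the same full twists, with $x$ corresponding to $y$.
\end{thm}

Our area form degenerates on $\partial D$, but this is harmless. Let $r$ be the distance to $\partial D$, and multiply the Hamiltonian, normalized to vanish on $\partial D$, by a cut-off function of $r$. The inequality $|\dot r|\le\mathrm{const}\cdot r$ persists. So orbits meeting the modified region stay near $\partial D$ for a bounded time, and are cylindrical. Theorem \ref{thm:CV}, applied to the modified isotopy, therefore gives a fixed point of the original one, at a definite distance from $\partial D$.

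\begin{lemma}\label{lem:pass}
If $\width(P)\le2k-6$, there is an essential non-cylindrical class of length at most $\width(P)+4$.
\end{lemma}

\begin{proof}
A change of a curve at one time can be made one level at a time, at an extra cost of at most $4$. So the levels $0$ and $k$ lie in the same component of the closed sublevel set $\{L\le\width(P)+4\}$. They lie in different components of $\{L=0\}$, because no strand closes up after one period. The inclusion of these two sets is thus not an isomorphism in homology. The relative homology of two consecutive sublevel sets is the sum of the indices of the classes in between. So some class of length in $(0,\width(P)+4]$ is essential. Its length is not a multiple of $2k$.
\end{proof}

The next lemma is a standard argument on maximal unlinked sets.

\begin{lemma}\label{lem:unlinked}
Let $(g_t)$ be a smooth isotopy of the closed disk, starting at the identity. Suppose that the boundary circle and all fixed points of $g_1$ have rotation number greater than $1$. Then any two distinct interior fixed points have non-zero linking number.
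\end{lemma}

\begin{proof}
Two sufficiently close fixed points have positive linking number. So there is a bound on the cardinality of a set of interior fixed points with trivial braid. Suppose that a maximal such set $E$ has at least two points. Deform the isotopy so that it fixes $E$, and blow up the points of $E$. We obtain an isotopy of a compact surface of Euler characteristic $1-|E|\neq0$.

This number is the index of the Nielsen class of fixed points with contractible trajectory, so there is such a fixed point $x$. It is not on the boundary, since all boundary circles have non-zero rotation number. Then $E\cup\{x\}$ has trivial braid, contradicting maximality.
\end{proof}

\subsection{Dynamical convexity and positivity}

Consider closed paths in a positive diagram which follow the strands forward in time. Such a path is an \emph{upper barrier} if, at each crossing it meets, it either goes straight or uses the two lower half-edges. \emph{Lower barriers} are defined symmetrically. A \emph{channel} is a lower barrier together with an upper barrier lying strictly above it.

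A channel survives cabling with positive twists: follow the lowest strands of the cables for the upper barrier, and the highest for the lower one. Moreover, a shortest curve in a channel, if its length is positive, lies in an essential class. Indeed, the strand which carries the upper barrier at time $j$ is weakly above this barrier at the times $j\pm1$. So leaving the channel at time $j$ increases the length by $2$, and similarly for the lower barrier. The class thus stays in the channel, and there is no face across which the length decreases.

Let $\Delta$ be the half twist. The next proof is close to the description of simple braids by sets of pairs used in \cite{Kr}.

\begin{lemma}\label{lem:channel}
If no power of a positive word $Q$ is divisible by $\Delta$, then some power of $Q$ has a channel.
\end{lemma}

\begin{proof}
For a positive word $V$, let $\mathcal S(V)$ be the set of pairs of positions $l<l'$ at which a disjoint lower and upper barrier, not required to close up, can end after running through $V$. Let $s_i$ be the transposition of $i$ and $i+1$. After a further letter $\sigma_i$, a pair $(l,l')\neq(i,i+1)$ can be continued to $(s_il,s_il')$. If $l'=i$ or $l=i+1$, it can also be continued to itself.

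For a simple braid $Y$, that is, a divisor of $\Delta$, let $\mathcal N(Y)$ be the set of pairs of final positions whose strands do not cross. We claim that $V$ has a simple suffix $Y$ such that $\mathcal N(Y)$ lies in the transitive closure of $\mathcal S(V)$. This is clear for the empty word. Assume it for $V$, and let $Y'$ be the greatest common suffix of $Y$ and $\Delta\sigma_i^{-1}$. The set $\mathcal N(Y')$ is the transitive closure of $\mathcal N(Y)\cup\{(i,i+1)\}$. The braid $Y'\sigma_i$ is a simple suffix of $V\sigma_i$, and $\mathcal N(Y'\sigma_i)$ is the image under $s_i$ of $\mathcal N(Y')\setminus\{(i,i+1)\}$.

A pair in this last set is connected by an increasing chain whose links are in $\mathcal S(V)$ or equal to $(i,i+1)$. If the link $(i,i+1)$ does not occur, apply $s_i$ to the chain. If it occurs, delete it, continue one adjacent link to itself, and apply $s_i$ to the others. In both cases we get a chain in $\mathcal S(V\sigma_i)$ connecting the image pair. This proves the claim.

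If $\mathcal S(V)$ is empty, the claim shows that $\Delta$ divides $V$. So disjoint barriers run through $Q^n$ for every $n$. For $n$ large they occupy the same pair of positions after two different numbers of periods. This gives a channel.
\end{proof}

\begin{prop}\label{prop:positive}
The braid of any finite union $B$ of interior periodic orbits of $f$ is conjugate to a positive braid.
\end{prop}

\begin{proof}
For a braid $\beta$, let $\inf\beta$ be the largest integer $m$ such that $\Delta^{-m}\beta$ is positive, and let $t_{\inf}(\beta)=\lim\inf(\beta^n)/n$. This number is homogeneous, invariant under conjugation and rational. The maximum of $\inf$ on the conjugacy class of $\beta$ is $\lfloor t_{\inf}(\beta)\rfloor$ \cite{LL1,LL2}.

Suppose that the braid $\beta$ of $B$ has $t_{\inf}(\beta)<0$. Then there are $n\geq1$ and $d\ge2$ such that $t_{\inf}(\Delta^{2d}\beta^n)=0$. So $\Delta^{2d}\beta^n$ is conjugate to a positive word $Q$, no power of which is divisible by $\Delta$. Replacing $n$ and $d$ by multiples, we may assume that $f^n$ fixes $B$ pointwise and, by Lemma \ref{lem:channel}, that $Q$ has a channel.

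Modify $f$ near $B$ by Lemma \ref{lem:tube}, with $m$ large, and add satellites with a prime $r>n$. Let $g$ be the $n$-th iterate of the modified map, with $d$ full turns added to its isotopy. By Lemmas \ref{lem:basic} and \ref{lem:tube} and compactness, $g$ satisfies the hypothesis of Lemma \ref{lem:unlinked}. The set $S$ of satellites contains no fixed point of $g$. Its braid is a positive cable $Q'$ of $Q$, which has a channel.

Every curve in this channel has positive length. Otherwise it would split the diagram, and two points of $B$ would have linking number zero, against Lemma \ref{lem:unlinked}. Let $y$ be a shortest curve in the channel. Its class is essential.

We use the following observation twice. Suppose that, for some area-preserving map having the braid $Q'$ on $S$, the curve $y$ is realized by a fixed point $x_1$ with positive rotation number. Modify this map near $x_1$ by Lemma \ref{lem:tube}, and add satellites of $x_1$. In the diagram, this adds a positive cable along $y$. The top of this cable and the old upper barrier form a channel. A shortest curve in it is essential. It is not cylindrical, since it crosses some strand of $Q'$ and no strand of the new cable. By Theorem \ref{thm:CV}, \emph{the modified map has a fixed point $x_2\ne x_1$ whose linking number with $x_1$ is zero.}

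Suppose first that $y$ is cylindrical. It then has linking number $j\ge1$ with every strand. Cut off the map near $\partial D$ and extend it to a larger disk, so that on an outer annulus its isotopy is the rigid rotation by $j$ turns. Any point $x_1$ inside this annulus realizes $y$. All other fixed points link $x_1$ positively, also after the modification near $x_1$. This contradicts the observation.

So $y$ is not cylindrical, and Theorem \ref{thm:CV} realizes it by a fixed point $x_1$ of $g$. After the modification near $x_1$, the hypothesis of Lemma \ref{lem:unlinked} still holds. The observation now contradicts that lemma. Hence $t_{\inf}(\beta)\ge0$, as required.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\varepsilon_0$ be as in Theorem \ref{thm:width} and put $\varepsilon=\varepsilon_0/10$. Choose a Hopf orbit $\gamma_0$ of almost minimal period. Rescale $\alpha$ so that $T(\gamma_0)=\frac12$ and every Hopf orbit has period at least $\frac12-\varepsilon$. It suffices to show that $\vol(\alpha)\ge\varepsilon_0/2$, for then the theorem holds with $C=1/(2\varepsilon_0)$.

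Let $\nu$ be given by Corollary \ref{cor:nu}. Write $\nu=\sum_ia_i\gamma_i+\nu_\partial$, where the $\gamma_i$ are distinct interior orbits and $\nu_\partial$ is the boundary component, of degree $e\in[0,1]$.

\paragraph{The braid.} Take a large number $K$ and primes $r_i=(a_i+o(1))K$. Modify $f$ near the $\gamma_i$ by Lemma \ref{lem:tube}, and put $r_i$ satellites around each point of $\gamma_i$. By Proposition \ref{prop:positive}, these satellites form a positive braid, up to conjugation.

If $e>0$, we also represent $\nu_\partial$. Take an odd prime $r=(e+o(1))K$ and $\omega'\in\frac1r\Z\setminus\Z$ with $\omega\le\omega'\le\omega+\frac2r$. Near $\partial D$, in coordinates $(\rho,\phi)$ where $\rho$ is the area up to the boundary, the Hamiltonian is $\rho\,h_t(\phi)$ to leading order, and the circle isotopy generated by $h$ is the projectivized linearized flow along $\gamma_0$. The construction of Lemma \ref{lem:tube} therefore applies, with $\log\rho$ in place of $\log|z|$ and with a path of projective circle isotopies whose rotation numbers lie in $[\omega,\omega']$. It makes the map a rigid rotation by $\omega'$ near $\partial D$. We add $r$ equally spaced points on an invariant circle there. A fixed point in the modified collar links each interior point at least $\omega-o(1)$ times, and each of the $r$ new points at least $\omega$ times.

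The new points surround the others. Their addition is compatible with positivity. Indeed, write $\omega'=b/r$ with $b>0$, and let $k'$ be the number of interior strands. The enlarged braid is the product of the interior braid and of $\tau^b$, where $\tau$ moves each outer point to the next one. It also contains, as a cable, the braid of a periodic orbit of the modified map to which the proof of Proposition \ref{prop:positive} applies. That proof only uses that, for each fixed $n$, the $n$-periodic points and the boundary circle have rotation numbers at least $-o(1)$, and this remains true for the modified maps by Lemma \ref{lem:tube}. So the braid of the whole set $S$ is conjugate to a positive word $P$.

The word $P$ has $k=(1+o(1))K$ strands, none of which closes up after one period. Its number of crossings is its exponent sum. So, for $K$ large,
\begin{equation}\label{eq:w}
w=\sum_{x\neq x'\in S}W(x,x')=\big(\link(\nu,\nu)+o(1)\big)k^2\le\big(\vol(\alpha)+\tfrac12+2\varepsilon\big)k^2 ,
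\end{equation}
where $W$ refers to the modified isotopy. We fix such a $K$, with $k\geq1/\varepsilon$.

\paragraph{Its width.} We claim that $\width(P)\ge2(1-\varepsilon_0)k$. Suppose not. By Lemma \ref{lem:pass} and Theorem \ref{thm:CV}, for each $m$ the modified map has a fixed point $x_m$ whose linking number with $S$ is at most
\[
\tfrac12\big(\width(P)+4\big)\le(1-8\varepsilon)k .
\]
A subsequence of $x_m$ converges to a fixed point $p$ of $f$.

If $p$ is interior, the linking number of $x_m$ with $S$ is eventually at least $(\link(p,\nu)-\varepsilon)k$. This is clear if $p$ is none of the $\gamma_i$, and follows from Lemma \ref{lem:tube} otherwise. By Corollary \ref{cor:nu} it is then at least $(1-3\varepsilon)k$, a contradiction.

If $p\in\partial D$, then $\omega$ is an integer, and $\omega\ge1$ by Lemma \ref{lem:basic}. The point $x_m$ then links every point of $S$ at least $1-o(1)$ times, which is again a contradiction. This proves the claim.

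\paragraph{Conclusion.} Theorem \ref{thm:width} gives $w\ge(\frac12+\varepsilon_0)k^2$. Together with \eqref{eq:w}, this yields $\vol(\alpha)\ge\varepsilon_0-2\varepsilon\ge\varepsilon_0/2$. \qed

\subsection{Proofs of Corollaries \ref{cor:cap} and \ref{cor:quot}}

For Corollary \ref{cor:cap}, the radial Liouville form on $\partial X$ descends to a dynamically convex form $\alpha$ on $\RP$, and $2\vol(\alpha)=\int_X\omega_0^2$. Let $\gamma$ be the Hopf orbit given by Theorem \ref{thm:main}. Its lift bounds a $\partial$-strong disk-like global surface of section of area $2T(\gamma)$. By a theorem of Edtmair \cite[Theorem 1.1]{Ed}, $X$ embeds symplectically into the cylinder of width $2T(\gamma)$. Hence
\[
c(X)^2\le4T(\gamma)^2\le4C\vol(\alpha)=2C\int_X\omega_0^2 .
\]

For Corollary \ref{cor:quot}, the group $G$ has an element of order two. This element acts freely, so it is $-\mathrm{Id}$. Thus $\RP$ covers $\Sph/G$ with degree $|G|/2$. The lift of $\alpha$ is dynamically convex and has volume $\frac{|G|}2\vol(\alpha)$. Apply Theorem \ref{thm:main} to it and project the resulting orbit. \qed

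\end{document}
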